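# Provable Matrix Completion from an Arbitrary Observation Pattern

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matrix completion is the problem of filling in a low-rank matrix from some of its entries. Algebraic results describe which entries a given observation pattern determines. Efficient exact algorithms, however, are known to succeed only on special patterns, such as random ones or very strong expanders. We develop a polynomial-time algorithm that has a guarantee for every pattern. If the rank-$r$ matrix has Gaussian factors, then with high probability the algorithm recovers each entry that the pattern would determine in a generic matrix of rank $r\,\mathrm{polylog}\,n$. The result has three features. (i) On every pattern it is optimal up to this logarithmic factor in the rank. (ii) It gives full recovery from every $r^2\,\mathrm{polylog}\,n$-connected pattern, which is also optimal up to logarithms. (iii) Its requirement on the pattern does not involve the condition number. The proof adapts the data-dependent noise recursion that Narayanamurthy and Vaswani used for robust subspace tracking.

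## I. Introduction

Matrix completion asks for a low-rank matrix when only a subset of its entries is given [2]. Most of its theory assumes that the observed positions are drawn at random. In that setting the optimal order of the number of samples is now known [3], [4]. In applications such as collaborative filtering, though, the positions are chosen by users or fixed by a design, and they can be clustered and very uneven. For a fixed set of positions, algebraic results tell us which missing entries are determined by the data [5]–[7], but they do not compute these entries efficiently.

This leaves a basic question open. *Can a typical low-rank matrix be completed in polynomial time from every pattern that carries enough information?* We show that it can, up to a polylogarithmic factor in the rank.

### A. Notation and Problem Setting

*Notation.* We write $A'$ for the transpose and $\sigma_k(A)$ for the $k$-th largest singular value (zero if there is none). The operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. The map $P_E$ sets the entries outside $E$ to zero. Logarithms are to base two, and $c,C$ are absolute constants that may change between uses.

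We write $x\lesssim y$ for $x\le (C\log^C n)\,y$. An event holds *whp* if it fails with probability at most $n^{-A}$, where $A$ is a large constant fixed in advance.

*Problem statement.* Let $n=n_1+n_2$ and $r\le\min(n_1,n_2)$. The unknown matrix is
$$L=U\Sigma V'\in\mathbb R^{n_1\times n_2},\qquad L_{ij}=u_i'\Sigma v_j. \tag{1}$$
The vectors $u_i,v_j$ are independent $N(0,I_r)$, and $\Sigma$ is a fixed, unknown, invertible $r\times r$ matrix. We observe $L_{ij}$ for $(i,j)$ in a fixed set $\Omega$, on which nothing is assumed. We view rows and columns as the vertices of a bipartite graph, and entries as its edges.

*Entries determined by a pattern.* Take generic vectors $x_i,y_j\in\mathbb R^R$. A *motion* assigns them velocities $\dot x_i,\dot y_j$. It changes entry $(i,j)$ at the rate $\dot x_i'y_j+x_i'\dot y_j$, and it *fixes* the entry if this rate is zero. The closure $\mathrm{cl}_R(\Omega)$ is the set of entries fixed by every motion that fixes $\Omega$.

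For $R\le\min(n_1,n_2)$, an entry of a generic rank-$R$ matrix takes finitely many values over all rank-$R$ completions exactly when it lies in $\mathrm{cl}_R(\Omega)$ [6]. So $\mathrm{cl}_r(\Omega)$ is the most that any method can recover.

### B. Related Work and our Contributions

*Related work.* Table I summarizes the known guarantees, and Sec. III discusses them. For $r\ge2$, the efficient methods that recover entries exactly all need a pattern of a special kind.

**Table I.** Guarantees for matrix completion.

| Approach | Pattern | Matrix | Conclusion |
|---|---|---|---|
| Nuclear norm [2]–[4] | uniformly random | incoherent | exact, efficient |
| Semi-random [8] | contains a random pattern | incoherent | high accuracy, efficient |
| Expanders [9] | $d$-regular, $\sigma_2=O(\sqrt d)$, $d\ge Cr^2$ | strongly incoherent | exact, efficient |
| Propagation [6], [10] | overlapping observed submatrices | generic | exact |
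| Weighted error [11], [12] | general | bounded entries | approximate, efficient |
| Algebraic [5]–[7] | arbitrary | generic | identifiability only |
| **This work** | **arbitrary** | **Gaussian factors** | **exact on $\mathrm{cl}_{r\,\mathrm{polylog}\,n}(\Omega)$, efficient** |

*Contributions.* Our main contribution is an algorithm that recovers all of $\mathrm{cl}_R(\Omega)$, with $R=r\,\mathrm{polylog}\,n$, for every $\Omega$. We know of no earlier guarantee of this kind, even for $r=2$.

On the way we show that a weighted nuclear norm program completes $L$ from any graph with minimum degree $r\,\mathrm{polylog}\,n$ and normalized spectral gap $c/\log^2n$. The guarantee of [9] needs a nearly Ramanujan graph and a degree quadratic in $r$.

The key idea comes from the analysis of simple-ReProCS by Narayanamurthy and Vaswani [1]. They replace randomness of the supports by randomness of the low-rank coefficients. Their least squares step leaves an error that is proportional to the current error. They bound its average over the fixed supports by a matrix Cauchy–Schwarz inequality, and they use a fresh mini-batch of coefficients in each update to obtain geometric decay. We run a recursion of this type on a dual certificate.

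### C. The need for random factors

Some assumption on the matrix is needed when the pattern is arbitrary. Deciding whether a partial matrix has a completion of rank three is NP-hard [13]. Under a graph coloring conjecture, completion remains hard for incoherent matrices with most entries revealed [14]. Model (1) is a quantitative version of the genericity assumed in [5]–[7].

### D. Paper Organization

Sec. II gives the algorithm and Theorem 2.2. Sec. III discusses earlier work, and Sec. IV explains the proof. Sec. V treats the case of a single well-connected piece, and Sec. VI concludes. The proof for arbitrary patterns is in Appendix A. The remaining appendices contain the concentration arguments, the time complexity and standard tools.

## II. The Algorithm and its Guarantee

### A. The algorithm

We use the parameters
$$M=\lceil C_0\log^{C_0}n\rceil,\quad s=rM^2,\quad \Delta=rM^4,\quad \rho=M^{-1/4},\quad \gamma=\frac{c}{\log^2n},\quad T=2\lceil C_1\log n\rceil .$$
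The constant $C_0$ is chosen last. Thus factors hidden by $\lesssim$ do not depend on $M$, and they can be made smaller than any fixed positive power of $M$.

The algorithm keeps a family of *blocks*. A block $B=I_B\times J_B$ is a submatrix, with at least $r$ rows and $r$ columns, on which $L$ has been computed. Let $|B|=|I_B|+|J_B|$. An entry is *known* if it lies in $\Omega$ or in a block.

*Linear steps.* Two rules enlarge a block. Each is also used with rows and columns exchanged.

- **Extend.** If a column outside $B$ has $r$ known entries in the rows of $B$, add it to $B$. Its other entries follow by solving for its coefficients in the column space of $L_B$.
- **Tie.** Consider unknowns $\theta_B\in\mathbb R^r$, one for each block, and the equations
$$u_i'\theta_B=u_i'\theta_{\tilde B}\quad\text{for all }B,\tilde B\text{ and all } i\in I_B\cap I_{\tilde B}. \tag{2}$$
Call $B$ and $\tilde B$ *tied* if, for generic $U$, every solution has $\theta_B=\theta_{\tilde B}$. If so, add the rows of $\tilde B$ to $B$.

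Tie does not need $U$. Choose $r$ columns $J_B^0$ in each block and substitute $\theta_B=\Sigma V_{J_B^0}'c_B$. Then (2) is a system in the $c_B$ with known coefficients. For $j\in J_B$, add the equations $L_{I_B\times J_B^0}c_B=L_{I_B,j}$. The system is consistent, and every solution has $\theta_{\tilde B}=\theta_B=\Sigma v_j$. This gives $L_{I_{\tilde B},j}$.

*Convex step.* New blocks come from the following structure.

**Definition 2.1.** A *piece* is a nonempty set $E$ of known entries, together with partitions of its rows $I$ and its columns $J$ into *nodes*. A node is either a *single* vertex or a *group*. Let $d_x$ be the number of edges of $E$ at a vertex or node $x$. We require the following.

1. A single has $d_x\ge\Delta/M=rM^3$.
2. A group has $d_x\ge s\Delta/M=r\Delta M$ and lies in one block. Each of its vertices has at most $\Delta$ edges. Each vertex on the opposite side has at most $r$ edges to it.
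3. If $m_{ab}$ edges join row node $a$ to column node $b$, then the matrix $G=(m_{ab}/\sqrt{d_ad_b})$ has $\sigma_2(G)\le1-\gamma$.

Given a piece, let $\mathcal X$ be the space of matrices $X\in\mathbb R^{I\times J}$ with two properties. On each row group $a$, the columns of $X$ lie in the column space of $U_a$. On each column group $b$, the rows of $X$ lie in the column space of $V_b$. These spaces are known from the blocks.

Place each vertex of the piece, independently and uniformly, in one of the *layers* $0,\dots,T$. Let $E_{l,l'}$ be the set of edges from rows in layer $l$ to columns in layer $l'$. The edges of $E_{0,l}\cup E_{l,0}$ have *level* $l$ and weight $\rho^l$. All other edges have weight zero. Let $\mu_x$ be the total weight at vertex $x$, and write $D=\mathrm{diag}(\mu_x)$ on either side. We solve
$$\min\ f(X):=\|D^{1/2}XD^{1/2}\|_*\quad\text{subject to}\quad X\in\mathcal X,\ \ P_E(X-L)=0. \tag{3}$$

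*Finding a piece.* The procedure **Peel** starts with all vertices and blocks *active*. A *link* is a known entry between active vertices that lies in no active block. A vertex is *heavy* if it has more than $\Delta$ links, and *light* otherwise. The *interior* of an active block consists of its light vertices that lie in no other active block. Its other vertices form its *boundary*. Peel repeats the following moves for as long as one applies.

- (P1) Delete a light vertex that lies in no active block.
- (P2) If an active block has at most $s$ boundary vertices, and at most $s\Delta$ links meet its interior, deactivate the block and delete its interior.

If active vertices remain, the procedure **Extract** forms a multigraph whose edges are the links. Heavy vertices become singles. Each light vertex is assigned to one active block containing it. The rows assigned to a block form a group, and so do the columns.

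Extract then repeats two operations. It removes any node whose degree is below the bound in Definition 2.1. In any component with $\sigma_2>1-\gamma$, it removes the edges of a cut of conductance at most $\sqrt{2\gamma}$, which Cheeger's inequality supplies. It returns a component that is left at the end, without its isolated vertices.

**Algorithm 1.** Start with no blocks, and repeat the following.

1. Apply Extend and Tie until no block grows, removing duplicate blocks.
2. Run Peel. If it deletes every vertex, output the known entries and stop.
3. Otherwise run Extract, solve (3), and add the block $I\times J$.

All choices other than the layers are made by a fixed rule.

### B. Main Result

**Theorem 2.2.** There is an absolute constant $C$ for which the following holds. For every pattern $\Omega$ and rank $r$ there is a set $\hat\Omega$, depending only on $\Omega$ and $r$, such that:

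1. $\hat\Omega\supseteq\mathrm{cl}_R(\Omega)$ for every $R\ge Cr\log^Cn$;
2. for every invertible $\Sigma$, with probability at least $1-n^{-10}$, Algorithm 1 outputs $L_{ij}$ for all $(i,j)\in\hat\Omega$;
3. given $\kappa\ge\max(\|\Sigma\|,\|\Sigma^{-1}\|)$, these entries can be computed to accuracy $\varepsilon$, with the same probability, in time $\mathrm{poly}(n,\log\kappa,\log(1/\varepsilon))$.

**Corollary 2.3.** The whole matrix is recovered in each of these cases:

1. $\Omega$ determines a generic matrix of some rank $R\ge Cr\log^Cn$ up to finitely many possibilities;
2. the bipartite graph $\Omega$ is $Cr^2\log^Cn$-vertex-connected.

*Proof.* Sec. V shows that (3) is exact on any fixed piece. Appendix A deduces the first two items of the theorem and the corollary. Appendix C proves the third item. ∎

### C. Discussion

*Optimality.* The recovered set contains $\mathrm{cl}_{r\,\mathrm{polylog}\,n}(\Omega)$, and no method can go beyond $\mathrm{cl}_r(\Omega)$. This comparison holds for each pattern and each entry separately.

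The exponent of $r$ in the connectivity bound is also tight. Take two large, fully observed diagonal blocks, and join rows of the first to columns of the second by a matching of $r^2-1$ entries. This pattern is $(r^2-1)$-connected. But the motions $\dot x_i=\Theta'x_i$, $\dot y_j=-\Theta y_j$ of the first block have $r^2$ parameters, so a nonzero one fixes the whole pattern.

*Limitations.* We do not reach $R=r$, and the power of $\log n$ is large. The pattern must be independent of the factors. The observations are read to polynomially many bits, and we prove no useful bound for noise of constant size. The contribution is theoretical, and we report no experiments.

## III. Discussion of Related Work

*Random patterns.* Candès and Recht [2] gave the first guarantee for nuclear norm minimization. The optimal sampling order for incoherent matrices was reached in [3], [4]. Kelner et al. [8] allow extra entries to be revealed on top of a random pattern. For random patterns these results are better than ours, because they cover all incoherent matrices and, in [3], [4], lose no logarithms. They do not apply when large parts of the matrix can never be observed.

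*Deterministic patterns.* The closest earlier guarantee is that of Bhojanapalli and Jain [9]. Our starting certificate is essentially theirs. Their result holds uniformly over a class of matrices, but it needs the normalized second singular value to be $O(1/r)$. We allow this value to be close to one within a piece, and we need no expansion of $\Omega$ itself.

Liu et al. [15] give conditions that involve the pattern and the matrix jointly. Cosse and Demanet [16] treat all connected patterns in rank one. The results of [11], [12] and [17] bound an average error and do not recover entries exactly.

*Algebraic and combinatorial results.* The link with rigidity theory is due to Singer and Cucuringu [5], and the closure is studied in [6]. Villányi [18] proved that highly connected graphs are globally rigid, which settled a conjecture of Lovász and Yemini. Connectivity conditions for completability appear in [19]. These results concern identifiability, and Corollary 2.3 is an algorithmic counterpart.

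*Borrowed techniques.* Besides [1], we use the following ideas.

- Building a certificate by successive corrections is the golfing scheme of Gross [20]. It uses fresh random observations in each step, which a fixed pattern does not provide.
- Weighting the nuclear norm by degrees is from [21].
- Merging completed submatrices appears in [10] and [22].
- The system (2) is familiar from scene analysis [23].
- The cutting procedure in Extract is the decomposition of [24].

## IV. Why the Algorithm Works: Main Ideas of the Proof

### A. Why a piece can be completed

Suppose that the piece is $d$-regular and has only singles, and ignore the weights. A dual certificate is a matrix $Z$, supported on $E$, that maps the singular spaces of $L$ onto each other in a prescribed way and is a strict contraction on their complements. The natural candidate is $Z_{ij}=u_i'v_j/d$. When $d\gg r$, its singular values are close to those of $G\otimes I_r$, so a small spectral gap suffices for the contraction. But $ZV$ and $Z'U$ are only approximately right.

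We remove the residual by the recursion of [1], with the layers as mini-batches. A residual $\alpha_i$ at row $i$ is fitted by the entries $\alpha_i'v_j$ on its edges to a fresh layer. This leaves noise proportional to $\alpha_i$. It also passes the matrix $\sum_iu_i\alpha_i'$ to column $j$. The $\alpha_i$ depend on the $u_i$ in a complicated way, but Cauchy–Schwarz bounds this sum whatever the dependence is.

The matrices passed to the fresh layer are independent of that layer. They can therefore be cancelled, up to smaller noise, by a flow inside it. After $O(\log n)$ updates the residual is negligible.

The target of the certificate itself depends on all the factors. This is the reason for the weights $\rho^l$. Layer $l$ changes the target so little that layer $l+1$ can absorb the change.

### B. Why an arbitrary pattern can be reduced to pieces

Completing dense subgraphs is not enough. A pattern may consist of many blocks with at most one entry between any two of them. This is why a piece may contain groups.

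The Tie rule ensures that blocks overlap very little. A count then shows that Extract finds a piece whenever Peel gets stuck. If instead Peel deletes everything, we reverse its moves and build a rank-$R$ motion that changes any chosen unknown entry. Such an entry is outside $\mathrm{cl}_R(\Omega)$.

## V. Proving Theorem 2.2 for a Single Piece

Fix a piece, and let $L,U,V$ denote their restrictions to it. By rotation invariance we may take $\Sigma$ to be diagonal and positive. A piece has at least $M$ vertices, so factors hidden by $\lesssim$ are at most $n$. We prove the following.

**Proposition 5.1.** Let $\Lambda=(n\rho^{-T})^C$. Whp, every $X\in\mathcal X$ satisfies
$$\|X-L\|_F\le\Lambda\big(f(X)-f(L)+\Lambda\|P_E(X-L)\|_F\big).$$
In particular, $L$ is the unique solution of (3).

### A. Fitting a residual in data-dependent noise

*A norm for residuals.* Let $E(x)$ be the set of edges at a vertex or node $x$. For a family $\alpha=(\alpha_i)_{i\in I}$ of vectors in $\mathbb R^r$, define
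$$N(\alpha)^2=\max_F\frac{\big\|\sum_{(i,j)\in F}\alpha_i\alpha_i'\big\|}{c(F)},\qquad c(F)=|F|+r\max_i|F\cap E(i)|.$$
The maximum is over the nonempty sets $F=E(x)\cap E(y)$, where $x$ and $y$ are vertices or nodes, possibly equal. Families indexed by columns are treated symmetrically.

The function $N$ is a norm, and it does not increase when the $\alpha_i$ are multiplied by scalars in $[-1,1]$. Taking $F$ to be one edge gives $\|\alpha_i\|^2\le2rN(\alpha)^2$. Definition 2.1 gives
$$\begin{aligned}&c(E(j))=d_j+r&&\text{for a column } j,\\&c(E(x))\le2d_x&&\text{for a column node or row group }x,\\&c(E(x)\cap E(j))\le2\Delta&&\text{for a group }x\text{ and a column }j.\end{aligned}\tag{4}$$
Summing degrees over the nodes adjacent to a vertex also gives $d_i,d_j\le|E|/(rM)$.

We use two direct consequences of Lemma D.3. Let $\theta_i$ be matrices of norm at most one that are independent of the $u_i$ involved. Let $0\le k_i\le d/(rM)$ be fixed numbers with $\sum_ik_i\le d$. Then whp
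$$N\big((\theta_iu_i)_i\big)\lesssim1, \tag{5}$$
$$\Big\|\sum_ik_i(u_iu_i'-I)\theta_i\Big\|\lesssim d/\sqrt M. \tag{6}$$
From now on we work on the event $N(u),N(v)\lesssim1$.

*Loads.* A *load* assigns a vector $g_x\in\mathbb R^r$ to each single and a matrix $\Theta_x\in\mathbb R^{r\times r}$ to each group. For singles we put $\Theta_i=u_ig_i'$ and $\Theta_j=g_jv_j'$. The load is *balanced* if $\sum_a\Theta_a=\sum_b\Theta_b$, where the sums run over row nodes and column nodes.

The *size* of a load is the largest of $N((g_i/d_i)_i)$, $N((g_j/d_j)_j)$ and the numbers $\|\Theta_x\|/d_x$ for groups $x$. Here the two families are zero on the vertices of groups.

A matrix $Z\in\mathbb R^{I\times J}$ has the balanced load $\ell(Z)$ given by
$$g_i=\sum_jZ_{ij}v_j,\qquad g_j=\sum_iZ_{ij}u_i,\qquad \Theta_x=\sum_{(i,j)\text{ meeting }x}Z_{ij}u_iv_j'.$$
We also define $Z^\flat=\sum_{i,j}Z_{ij}p_iq_j'$. Here $p_i=e_i/\sqrt{d_i}$ for a single, and $p_i=e_a\otimes u_i/\sqrt{d_a}$ for $i$ in a group $a$. Different nodes use disjoint coordinates. The $q_j$ are defined likewise from the $v_j$.

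*The guarantee.*

**Theorem 5.2.** Let $N(\alpha)\le1$. Let $W$ be a set of columns such that $(v_j)_{j\in W}$ is independent of $(\alpha,U)$. Put $Z_{ij}=\alpha_i'v_j$ on the edges with $j\in W$, and zero elsewhere. Let $k_i$ count the edges from $i$ to $W$, and let
$$\Gamma_x=\sum_{(i,j)\in E(x),\ j\in W}u_i\alpha_i'.$$
Define the *nominal load* to be $k_i\alpha_i$ at a single row, $\Gamma_jv_j$ at a single column, and $\Gamma_x$ at a group. Then whp:

1. $\|\Gamma_x\|\lesssim d_x$ for every column node and every row group;
2. $\ell(Z)$ differs from the nominal load by a load of size $\lesssim\rho^2$;
3. $\|Z^\flat\|\lesssim1$.

The symmetric statement holds for $Z_{ij}=u_i'\beta_j$. In it $\Gamma_x=\sum\beta_jv_j'$, and the nominal load at a single row is $\Gamma_i'u_i$.

The proof is in Appendix B. Note that $\alpha$ may depend on $U$ in any way.

### B. Two simple lemmas

Let $\nu=1/(T+1)$. Let $\mathcal G_l$ be the multigraph with edges $E_{l,l}$ whose nodes are all the groups and the singles of layer $l$.

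**Lemma 5.3.** Whp the following hold for some $\eta\lesssim\rho^2$.

1. Each single has $(1\pm\eta)\nu d_x$ edges to each layer. Each group has $(1\pm\eta)\nu^2d_x$ edges in each $E_{l,l'}$. Also $|E_{0,0}|\gtrsim|E|$.
2. The normalized biadjacency matrix of each $\mathcal G_l$ has $\sigma_2\le1-\gamma/2$.
3. Define $p_i^0,q_j^0$ like $p_i,q_j$, with $d_x$ replaced by $\nu d_x$ for singles and by $\nu^2d_x$ for groups. Then $\sum_{E_{0,0}}(u_i'v_j)\,p_i^0(q_j^0)'$ has $\sigma_{r+1}\le1-\gamma+\eta$.

This is proved in Appendix B. Below we condition on layers that satisfy the first two items.

**Lemma 5.4.** Let $X(t)$ be a smooth path of invertible $r\times r$ matrices with $\dot X=AX+XB$. Its orthogonal polar factor satisfies $\|\dot O\|\le C\log(2r)\,(\|A\|+\|B\|)$.

*Proof.* In singular vector coordinates, $\dot O_{kl}=(\dot X_{kl}-\dot X_{lk})/(\sigma_k+\sigma_l)$. So it suffices to bound the norm of entrywise multiplication by
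$$\frac{\sigma_k}{\sigma_k+\sigma_l}=\frac12+\frac12\tanh\frac{t_k-t_l}2,\qquad t_k=\ln\sigma_k .$$
A logarithmic bound is known [25], and we include a short argument.

Shorten every gap between consecutive $t_k$ that exceeds $3\ln(2r)$ to that length. This changes each multiplier by at most $(2r)^{-3}$, and so changes the norm by at most one. After a shift, $|t_k|\le t^*:=3r\ln(2r)$. Now use
$$\tanh(t/2)=2\int_0^\infty\frac{\sin\omega t}{\sinh\pi\omega}\,d\omega .$$
By the addition formula, entrywise multiplication by $\sin\omega(t_k-t_l)$ has norm at most $2\min(1,\omega t^*)$. The resulting integral is $O(\log 2r)$. ∎

### C. Definitions and main claim

*Coordinates for $\mathcal X$.* For a row group let $K_a=\sum_{i\in a}\mu_iu_iu_i'$. By Lemma 5.3 and (6), for some $\zeta\lesssim\rho$,
$$\Big\|\frac{K_a}{\nu^2d_a}-I\Big\|\le\zeta,\qquad \mu_i=(1\pm\zeta)\rho^l\nu d_i\ \text{ for a single in layer }l. \tag{7}$$
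Let $\hat p_i=e_i/\sqrt{\mu_i}$ for a single, and $\hat p_i=e_a\otimes K_a^{-1/2}u_i$ for $i$ in a group $a$. Define $\hat q_j$ likewise. Then $\sum_i\mu_i\hat p_i\hat p_i'=I$.

Every $X\in\mathcal X$ can be written uniquely as $X_{ij}=\hat p_i'\hat X\hat q_j$. With $Z^\sharp=\sum Z_{ij}\hat p_i\hat q_j'$, we have
$$f(X)=\|\hat X\|_*,\qquad \langle Z,X\rangle=\langle Z^\sharp,\hat X\rangle,\qquad (DXD)^\sharp=\hat X.$$
If $Z$ is supported on rows in layers $\le l$ and columns in layers $\le l'$, then (7) gives
$$\|Z^\sharp\|\lesssim\rho^{-(l+l')/2}\|Z^\flat\|. \tag{8}$$

We have $\hat L=\hat U\Sigma\hat V'$, where $\hat U=\sum_i\mu_i\hat p_iu_i'$ and $\hat V=\sum_j\mu_j\hat q_jv_j'$. Let $\mathcal T=\{\hat UA'+B\hat V'\}$ be the tangent space at $\hat L$. The blocks of $Z^\sharp\hat V$ are $g_i'/\sqrt{\mu_i}$ and $K_a^{-1/2}\Theta_a$, and similarly on the other side. Hence $\ell(Z)$ determines the projection $P_{\mathcal T}Z^\sharp$.

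*The targets.* Let $\mu^l$ and $D_l$ be the vertex weights from the edges of level at most $l$. Let $w_l$ be the total weight of these edges. Put
$$S_l=(U'D_lU/w_l)^{1/2},\qquad \tilde S_l=(V'D_lV/w_l)^{1/2},$$
and let $O_l$ be the polar factor of $S_l\Sigma\tilde S_l$. Define $H_{-1}=0$ and
$$H_l=D_lU\,S_l^{-1}O_l\tilde S_l^{-1}\,V'D_l/w_l .$$
Then $H_l$ depends only on layers $\le l$. The matrix $H_T^\sharp$ is $\hat L$ with its nonzero singular values replaced by ones.

**Claim 5.5.** Whp there is a matrix $Z$ supported on $E$, with entries at most $n^C$ in magnitude, such that $\ell(Z)=\ell(H_T)$ and $\sigma_{r+1}(Z^\sharp)\le1-\gamma/2$.

### D. The three main lemmas and their proofs

**Lemma 5.6 (One update).** Let $\ell$ be a balanced load of size $\tau$ that is determined by layers $<l$ and vanishes at the singles of layers $\ge l$. There is a matrix $Z$, determined by layers $\le l$ and supported on the edges within them, such that whp
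$$\mathrm{size}(\ell-\ell(Z))\lesssim\rho^2\tau,\qquad\|Z^\flat\|\lesssim\tau,\qquad|Z_{ij}|\le n^C\tau .$$

*Proof.* By scaling, let $\tau=1$.

*Step 1: move the load to layer $l$.* For a single $x$ in an earlier layer, let $k_x$ count its edges to layer $l$. Set $\alpha_i=g_i/k_i$ and $\beta_j=g_j/k_j$ at these singles, and zero elsewhere. Since $d_x/k_x\lesssim1$, we have $N(\alpha),N(\beta)\lesssim1$.

Apply Theorem 5.2 to $\alpha$ with the columns of layer $l$, and to $\beta$ with the rows of layer $l$. The two nominal loads cancel $\ell$ at the earlier singles. What remains has the form
$$g_i=\Psi_i'u_i,\qquad g_j=\Psi_jv_j,\qquad\Theta_x=\Psi_x \tag{9}$$
at the singles and groups of $\mathcal G_l$. Here $\Psi_x=-\Gamma_x$ at a single, and $\Psi_x$ is the old group load minus $\Gamma_x$ at a group. The $\Psi_x$ are determined by layers $<l$, and $\|\Psi_x\|\lesssim d_x$. In terms of the old load,
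$$\sum_a\Psi_a=\sum_{\text{row groups}}\Theta_a-\sum_{\text{single }j}g_jv_j',\qquad \sum_b\Psi_b=\sum_{\text{column groups}}\Theta_b-\sum_{\text{single }i}u_ig_i'.$$
These two sums are equal because $\ell$ is balanced.

*Step 2: find a flow.* We construct matrices $\phi_x$ with $\|\phi_x\|\lesssim1$ and
$$\sum_{\text{edges }ab\text{ of }\mathcal G_l\text{ at }x}(\phi_a+\phi_b)=\Psi_x\quad\text{for every node }x\text{ of }\mathcal G_l. \tag{10}$$
Let $P$ be the random walk on $\mathcal G_l$. Put $\psi_x=\pm\Psi_x/\deg_{\mathcal G_l}(x)$, with the plus sign on row nodes. Then $\|\psi_x\|\lesssim1$, and $\psi$ has stationary mean zero. Let
$$\chi=\tfrac12\sum_{t\ge0}\Big(\frac{I+P}2\Big)^t\psi .$$
By Lemma 5.3, each row of the $t$-th power is within $\min\{2,\,n^2(1-\gamma/4)^t\}$ of the stationary distribution in the 1-norm. So $\|\chi_x\|\lesssim1$ and $(I-P)\chi=\psi$. Taking $\phi_x=\pm\chi_x$, with the same signs, gives (10). The $\phi_x$ are independent of layer $l$.

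*Step 3: cancel (9).* Put the value $u_i'(\phi_a+\phi_b)v_j$ on each edge $(i,j)\in E_{l,l}$, where $i\in a$ and $j\in b$.

Consider the part $u_i'\phi_av_j$. By (5), Theorem 5.2 applies with $\alpha_i=\phi_a'u_i$ on layer $l$. The nominal load at a single row is $k_i\phi_i'u_i$. At a column node or row group $x$, it is given by the matrix $\sum u_iu_i'\phi_a$, summed over the edges of $\mathcal G_l$ at $x$.

Each row has at most $d_x/(rM)$ edges in $E(x)$. So by (6), this matrix differs from $\sum\phi_a$ by $\lesssim\rho^2d_x$. At single columns the difference multiplies $v_j$ and is independent of the column vectors of layer $l$. By (5), it contributes size $\lesssim\rho^2$.

The part $u_i'\phi_bv_j$ is symmetric. By (10), the two parts together have the load (9), up to size $\lesssim\rho^2$.

Let $Z$ be the sum of the four matrices used. Theorem 5.2 bounds $\|Z^\flat\|$, and the entries of $Z$ are $\lesssim r$. ∎

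Let $Z_l$ have the entries $\rho^lu_i'v_j$ on the edges of level $l$, and zero elsewhere.

**Lemma 5.7 (Adding a layer).** Whp, $\ell(H_l-H_{l-1}-Z_l)$ has size $\lesssim\rho^{l+2}$ for $0\le l\le T$, and $\|Z_l^\sharp\|\lesssim\rho^{l/2}$.

*Proof.* Apply Theorem 5.2 to $E_{0,l}$ and $E_{l,0}$, with $\alpha$ equal to $u$ on the relevant layer. Together with (8), this gives the norm bound.

For the load, by symmetry it suffices to treat the row nodes. Say that vectors $(z_i)_{i\in I}$ *generate* the row load equal to $z_i$ at singles and to $\sum_{i\in a}u_iz_i'$ at groups. Put $\delta_i=\mu_i^l-\mu_i^{l-1}\le\rho^ld_i$, with $\mu^{-1}=0$. By Theorem 5.2, the row load of $Z_l$ is generated by $\delta_iu_i$, up to size $\lesssim\rho^{l+2}$. The row load of $H_l$ is generated by $\mu_i^l\Phi_l'u_i$, where $\Phi_l=S_l^{-1}O_l\tilde S_l$.

By (6), the sum of $u_iu_i'-I$ over the edges of any one level has norm $\lesssim\rho^2|E|$. Also $w_l\gtrsim|E|$ and $w_l-w_{l-1}\le\rho^l|E|$. Hence $\|S_l^2-I\|\lesssim\rho^2$, and $\|S_l^2-S_{l-1}^2\|\lesssim\rho^{l+2}$ for $l\ge1$.

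The square root is Lipschitz near $I$, so the same two bounds hold for $S_l$ and $\tilde S_l$. Apply Lemma 5.4 to $S\Sigma\tilde S$, with $S$ and $\tilde S$ moving along line segments. Since $\Sigma$ has polar factor $I$, the two bounds hold for $O_l$, and therefore for $\Phi_l$.

The remaining row load is generated by
$$\delta_i(\Phi_l-I)'u_i+\mu_i^{l-1}(\Phi_l-\Phi_{l-1})'u_i .$$
Each term applies one common matrix to scalar multiples of the $u_i$. Since $N(u)\lesssim1$ and $\mu_i^{l-1}\le d_i$, its size is $\lesssim\rho^{l+2}$. No independence is needed here. ∎

**Lemma 5.8 (Exact removal).** Whp, every balanced load with entries at most one in magnitude equals $\ell(Z)$ for some $Z$ with entries at most $n^C$. This $Z$ is supported on edges that meet layer $0$ or lie within layers $\le T/2$. The constant $C$ does not depend on $C_1$.

*Proof.* Let $\mathcal L$ be the space of balanced loads that vanish at the singles outside layer $0$. It is determined by layer $0$.

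For a single row $i$ outside layer $0$, let $Q_i=\sum v_jv_j'$, summed over its neighbors in layer $0$. By (6), $Q_i\succeq I$. The entries $g_i'Q_i^{-1}v_j$ on these edges reproduce $g_i$ exactly. Doing the same for columns reduces any balanced load to one in $\mathcal L$, with a loss of a factor $n^C$.

Choose an orthonormal basis of $\mathcal L$ that depends only on layer $0$. Apply Lemma 5.6 to each basis element with $l=1,\dots,T/2$ in turn. Each update at least halves the size. Then reduce the result to $\mathcal L$ again.

By linear extension we obtain a map $\mathcal Z$ from $\mathcal L$ to matrices with the required support. It has norm at most $n^C$, and $\ell\circ\mathcal Z$ maps $\mathcal L$ to itself. For large $C_1$,
$$\|\mathrm{id}-\ell\circ\mathcal Z\|\le n^C2^{-T/2}\le\tfrac12 .$$
So $\mathcal Z\circ(\ell\circ\mathcal Z)^{-1}$ is a right inverse of $\ell$ on $\mathcal L$, of norm at most $2n^C$. ∎

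*Proof of Claim 5.5.* Let $\ell_0=\ell(H_0-Z_0)$. For $l\ge1$, apply Lemma 5.6 to $\ell_{l-1}$ to obtain a matrix $Y_l$, and set
$$\ell_l=\ell_{l-1}-\ell(Y_l)+\ell(H_l-H_{l-1}-Z_l).$$
This load meets the hypotheses of Lemma 5.6 for the next layer. Its size satisfies $\tau_l\le\lambda\rho^2(\tau_{l-1}+\rho^l)$ for a fixed $\lambda\lesssim1$, with $\tau_{-1}=0$. Since $\lambda\rho\le\frac12$, induction gives $\tau_l\le2\lambda\rho^{l+2}$. By (8),
$$\|Y_l^\sharp\|\lesssim\rho^{-l}\tau_{l-1}\lesssim\rho .$$

Lemma 5.8 gives $Y_*$ with $\ell(Y_*)=\ell_T$ and entries at most $n^C\rho^T$. By its support and (8), $\|Y_*^\sharp\|\le n^C\rho^{T/2}\le\rho$ for large $C_1$.

Put $Z=\sum_lZ_l+\sum_lY_l+Y_*$. Then $\ell(Z)=\ell(H_T)$ and $\|Z^\sharp-Z_0^\sharp\|\lesssim\sqrt\rho$. By Lemma 5.3(3) and (7), $\sigma_{r+1}(Z_0^\sharp)\le1-\gamma+\eta+C\zeta$. The claim follows for large $C_0$. ∎

*Proof of Proposition 5.1.* The claim gives $Z^\sharp=H_T^\sharp+W$ with $W\perp\mathcal T$. The singular values of $Z^\sharp$ are $r$ ones together with those of $W$. Hence $\|W\|\le1-\gamma/2$.

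Write $\hat X-\hat L=\hat X_1+\hat X_2$, with $\hat X_1\in\mathcal T$ and $\hat X_2\perp\mathcal T$. The subgradient inequality for the nuclear norm gives
$$f(X)-f(L)\ge\langle H_T^\sharp,\hat X_1\rangle+\|\hat X_2\|_*\ge\langle Z,X-L\rangle+\tfrac\gamma2\|\hat X_2\|_* . \tag{11}$$

Let $\Lambda_0=(n\rho^{-T})^C$. Lemma 5.8 gives a matrix $Y$, supported on $E$, with the same load as $DX_1D$. It satisfies $\|Y\|_F,\|Y^\sharp\|_F\le\Lambda_0\|\hat X_1\|_F$ and $P_{\mathcal T}Y^\sharp=\hat X_1$. Therefore
$$\|\hat X_1\|_F^2=\langle Y,X-L\rangle-\langle Y^\sharp,\hat X_2\rangle,$$
and so
$$\|\hat X_1\|_F\le\Lambda_0\big(\|P_E(X-L)\|_F+\|\hat X_2\|_F\big).$$
Combine this with (11), using that $Z$ is supported on $E$ and that $\|X-L\|_F\le\Lambda_0\|\hat X-\hat L\|_F$. ∎

## VI. Conclusions and Future Work

For low-rank matrices with Gaussian factors, efficient recovery matches identifiability on every observation pattern, up to a polylogarithmic factor in the rank.

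Three questions remain. The first is whether the factor can be made constant. The second is whether the algorithm can be made stable to noise at the level that each pattern allows. The third concerns patterns that depend on the entries of the matrix, for which the layers are no longer independent mini-batches.

## Appendix A. Proof of Theorem 2.2 and Corollary 2.3 for an Arbitrary Pattern

Call a family of blocks *closed* if step 1 of Algorithm 1 leaves it unchanged. In a closed family, two blocks share fewer than $r$ rows. Otherwise Extend would give them the same columns, and then the same rows. The same holds for columns. It follows that no two blocks are tied.

Put $h=32r\log n$. We assume for now that there are at most $n+1$ blocks. Lemma A.3 justifies this by induction.

**Lemma A.1.** In any subfamily of $m$ blocks of a closed family, a block shares on average at most $h$ vertices with the others. Consequently, the union has at least $\sum_B|B|-(m-1)h$ vertices.

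*Proof.* Let $k$ be the number of rows that lie in two or more of the $m$ blocks. For almost every $U$, system (2) has a solution with all $\theta_B$ distinct, because a vector space is not a finite union of proper subspaces.

Consider the semialgebraic set of pairs $(\theta,U)$ that solve the equations of the subfamily with distinct $\theta_B$. For fixed $\theta$, each shared row has $u_i$ confined to a proper subspace. So the set has dimension at most $rm+rn_1-k$. Its projection to $U$ has dimension $rn_1$. Hence $k\le rm$.

For $t=2,4,8,\dots$, let $k_t$ count the rows that lie in at least $t$ and fewer than $2t$ of the blocks. Keep each block independently with probability $1/t$. Such a row remains shared with probability at least $1/4$. Applying the last bound to the kept blocks gives $k_t/4\le rm/t$. So these rows account for at most $8rm$ incidences with blocks.

Sum over the at most $2\log n$ values of $t$, and over rows and columns. This proves the first statement. For the second, repeatedly remove a block that shares at most $h$ vertices with the rest. ∎

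**Lemma A.2.** If Peel stops with active vertices, Extract returns a piece that is contained in no block.

*Proof.* Suppose that there are $m$ active blocks and $e$ links. At least $m/2$ active blocks share at most $2h\le s/2$ vertices with the others. Since (P2) does not apply, each of these has more than $s/2$ unshared heavy vertices, or more than $s\Delta$ links at its interior. In both cases its unshared vertices carry more than $s\Delta/2$ link ends. Thus $m\le8e/(s\Delta)$.

If $m=0$, every active vertex is heavy. So $e>0$ in all cases. There are at most $2e/\Delta$ singles and $2m$ groups. Removing nodes of low degree therefore deletes at most $2e/M+16e/M$ edges in total.

Charge each cut to the edge ends on its side of smaller volume. An end is charged at most $\log(2e)$ times, and at most $\sqrt{2\gamma}$ each time. If the constant in $\gamma$ is small, the cuts delete at most $e/2$ edges. So a nonempty component remains.

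This component meets the degree and gap conditions, and the vertices of its groups are light. Consider a vertex opposite a group. If it belongs to the group's block, it has no links to the group. Otherwise it has fewer than $r$, because Extend does not apply. So the component is a piece. It has at least $r$ rows and $r$ columns, since all vertex degrees are at most $|E|/(rM)$.

Suppose that the piece lies in a block $B$. Its edges are links, so $B$ is inactive and has at most $s$ active vertices. A piece with a single has more than $s$ vertices, which is impossible. A piece with a group contains at least $rM$ rows, or $rM$ columns, of an active block. Then $B$ shares these with that block, which is also impossible. ∎

**Lemma A.3.** Every block of a closed family produced by the algorithm has more than $s$ vertices, and at most $n$ pieces are extracted.

*Proof.* A piece with a single has more than $s$ vertices. A piece with a group is merged with an older block by Extend. This gives the first statement by induction.

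Consider the potential $\sum_B(|B|-2h)$ on closed families. By Lemma A.1 it is at most $n$. Compare the closed families before and after a piece is added. Each old block lies in exactly one new block.

By Lemma A.1, a new block that contains $t\ge1$ old blocks contributes at least their total plus $(t-1)h$. The new block that contains the piece is not an old block, by Lemma A.2. So it strictly enlarges one old block, or contains several, or contains none and contributes more than $s-2h$. In each case the potential rises by at least one. ∎

Let $\hat\Omega$ be the final set of known entries.

**Lemma A.4.** If $R\ge C\Delta\log n$, then $\mathrm{cl}_R(\Omega)\subseteq\hat\Omega$.

*Proof.* We first record a fact. Suppose that a bipartite graph on at most $n$ vertices has degrees at most $\Delta+1$ and at most $\Delta^2$ edges. Then for generic vectors in dimension at least $R-s$, the matrices $x_iy_j'$ on its edges are linearly independent.

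To prove this it suffices to exhibit one choice of vectors. Assign the rows to $\Delta$ classes at random. By Chernoff's bound, for some assignment each column has $O(\log n)$ neighbors in each class, and each class meets $O(\Delta\log n)$ edges. Give the classes mutually orthogonal subspaces whose dimension is the first of these bounds. Choose each $x_i$ generically in its subspace, and choose the $y_j$ generically.

A linear relation now splits over the classes. Within a class it splits over the columns, since their $y_j$ are independent. Within a class and a column it is trivial, since the $x_i$ are independent. This proves the fact.

Now fix $e^*\notin\hat\Omega$. The last run of Peel deleted every vertex. We reverse its moves, keeping a motion of the active vertices that fixes all known entries between them. Velocities already assigned are never changed. At the move that makes both ends of $e^*$ active, we also give $e^*$ the rate one.

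*Reversing (P1).* The restored vertex has at most $\Delta$ known entries to active vertices, and possibly $e^*$. The vectors at the other ends are independent. So these rates can be prescribed freely.

*Reversing (P2).* The motion fixes all entries between boundary vertices of the block $B$. On each side the boundary vectors are independent. Hence there is a matrix $\Theta$ with
$$\dot x_i=\Theta'x_i,\qquad\dot y_j=-\Theta y_j$$
on the boundary, because the two prescriptions give the same value to $x_i'\Theta y_j$. Use the same formulas on the interior. This fixes every entry of $B$.

We may still add to $\Theta$ any bilinear form that vanishes on the boundary vectors. Such forms act on quotient spaces of dimension at least $R-s$, in which the other vectors have generic images.

The entries left to control are the links at the interior, and possibly $e^*$. Each joins the interior to a vertex outside $B$, and adding $\Theta_1$ changes its rate by $\pm x_i'\Theta_1y_j$. There are at most $s\Delta+1\le\Delta^2$ such entries. An interior vertex meets at most $\Delta+1$ of them, and an outside vertex at most $r$. By the fact above, their rates can be prescribed freely.

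At the end we have a motion that fixes $\Omega$ but not $e^*$. ∎

*Proof of Theorem 2.2, items 1 and 2.* The sequence of blocks and pieces depends only on $\Omega$ and $r$. So Proposition 5.1 applies to each of the at most $n$ pieces, and a union bound covers them all. The linear steps are correct almost surely. This proves item 2. Item 1 is Lemma A.4. ∎

*Proof of Corollary 2.3.* In the first case, $\mathrm{cl}_R(\Omega)$ contains every entry.

For the second, let $\Omega$ be $2s\Delta$-connected, and consider the first move in the last run of Peel. It is not (P1), because all degrees exceed $\Delta$. So it is (P2) for some block $B$, whose interior is nonempty by Lemma A.3.

The interior has at most $s+s\Delta$ neighbors outside itself, and this is too few to separate the graph. So every vertex outside $B$ is linked to the interior, and there are at most $s\Delta$ such vertices. Each would have at least $s\Delta\ge r$ neighbors in $B$, and Extend would apply. Hence $B$ is the whole matrix. ∎

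## Appendix B. Proofs of Theorem 5.2 and Lemma 5.3

Recall that $\rho^2=M^{-1/2}$. We write $i\sim j$ for $(i,j)\in E$.

**Lemma B.1.** Let $A_j$ be matrices with $r$ columns, independent of those $v_j$ for which $A_j$ is not identically zero. For a column node $b$ put $A_b=\sum_{j\in b}A_j$. Suppose that
$$\|A_j\|_F^2\lesssim\frac{d_j}M,\qquad\Big\|\sum_j\frac{A_jA_j'}{d_j+r}\Big\|\lesssim1,\qquad\Big\|\sum_b\frac{A_bA_b'}{d_b}\Big\|\lesssim1 .$$
Then whp $Y=\sum_jA_jv_jq_j'$ satisfies $\|YY'-\sum_bA_bA_b'/d_b\|\lesssim\rho^2$.

*Proof.* Write $Y=[Y_1,Y_2]$, where $Y_1$ has the coordinates of the singles and $Y_2$ those of the groups. Then $Y_1Y_1'=\sum A_jv_jv_j'A_j'/d_j$, summed over singles. By Lemma D.3, it is within $\lesssim M^{-1/2}$ of its mean.

Next, $Y_2=\sum A_jv_jv_j'B_j'$, with $B_j=(e_b\otimes I)/\sqrt{d_b}$ for $j\in b$. Its mean has the blocks $A_b/\sqrt{d_b}$ and has norm $\lesssim1$. Up to $\lesssim$, the squares of the three terms in Lemma D.3 are at most
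$$\max_b\frac{r(\Delta+r)}{d_b},\qquad\max_b\sum_{j\in b}\frac{d_j}{Md_b},\qquad\max_b\frac{r\Delta}{Md_b}.$$
Each is at most $2/M$. Adding $Y_1Y_1'$ and $Y_2Y_2'$ gives the result. ∎

*Proof of Theorem 5.2.* Condition on $\alpha$ and $U$. Item 1 follows from Lemma D.1 and (4).

*Item 2, singles.* The nominal load is exact at single columns. At a single row, the error divided by $d_i$ is
$$\epsilon_i=\frac1{d_i}\sum_{j\in W,\ j\sim i}(v_jv_j'-I)\alpha_i .$$
Fix a set $F$ from the definition of $N$. Form the matrix with one column $\epsilon_i$ for each edge of $F$ at a single row $i$. It equals $\sum_{j\in W}(v_jv_j'-I)B_j'$, where $B_j$ has the rows $\mathbb 1\{i\sim j\}\alpha_i'/d_i$.

We have $\sum_F\|\alpha_i\|^2\le r\,c(F)$ and $d_i\ge rM$. Therefore
$$\sum_j\|B_j\|_F^2\le\frac{c(F)}M,\qquad r\|B_j\|_F^2\le\frac{c(F)}{M^2}.$$
The matrix $\sum_jB_jB_j'$ is an entrywise product. One factor is the Gram matrix of these $\alpha_i$, of norm at most $c(F)$. The other is positive semidefinite with diagonal at most $1/(rM)$. By Schur's inequality, $r\|\sum_jB_jB_j'\|\le c(F)/M$. Lemma D.3 now gives $N(\epsilon)\lesssim M^{-1/2}$.

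*Item 2, groups.* At a group $x$ the error is $\sum_{j\in W}\theta_{x,j}(v_jv_j'-I)$. Here $\theta_{x,j}=\sum_{F_j}u_i\alpha_i'$ and $F_j=E(x)\cap E(j)$. By Lemma D.1 and (4),
$$\theta_{x,j}\theta_{x,j}'\preceq2\Delta\sum_{F_j}u_iu_i',\qquad\|\theta_{x,j}\|_F^2\lesssim r\Delta|F_j|. \tag{12}$$
The squares of the three terms in Lemma D.3 are thus $\lesssim r\Delta d_x$, $\lesssim r\Delta d_x$ and $\lesssim r^2\Delta^2$. Each is $\lesssim d_x^2/M$.

*Item 3.* We have $Z^\flat=\sum_{j\in W}A_jv_jq_j'$, with $A_j=\sum_{i\sim j}p_i\alpha_i'$. By (12),
$$\|A_j\|_F^2=\sum_{\text{single }i\sim j}\frac{\|\alpha_i\|^2}{d_i}+\sum_{\text{row groups }a}\frac{\|\theta_{a,j}\|_F^2}{d_a}\lesssim\frac{d_j}M .$$
For a column or column node $x$, Lemma D.1 gives $A_xA_x'\preceq c(E(x))\sum_{E(x)}p_ip_i'$. Also $\|\sum_Ep_ip_i'\|\lesssim1$, because $N(u)\lesssim1$. With (4), these bounds verify the hypotheses of Lemma B.1, which gives $\|Z^\flat\|\lesssim1$. ∎

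*Proof of Lemma 5.3.* Item 1 is Chernoff's bound. For a group, first expose the layers of its own vertices, each of which carries at most $\Delta$ edges. Then expose the opposite side, where each vertex carries at most $r$ of the group's edges. For $E_{0,0}$, expose the two sides in turn and use $d_i,d_j\le|E|/(rM)$.

For the other items, replace all factor vectors by any one of the three types in Lemma D.3, including inside $p_i$ and $q_j$. The proofs of (5), Lemma B.1 and item 3 above use only Lemma D.3, so they remain valid.

Let $Y=\sum_E(u_i'v_j)p_iq_j'$. As in item 3, Lemma B.1 shows that $YY'$ is within $\lesssim\rho^2$ of $BB'$, where
$$B'=\sum_i\tilde A_iu_ip_i',\qquad\tilde A_i=\sum_b\frac{m_{ib}}{\sqrt{d_b}}\,e_b\otimes I,$$
and $m_{ib}$ counts the edges from $i$ to $b$.

Since $m_{ib}\le d_b/(rM)$, we have $\|\tilde A_i\|_F^2\le d_i/M$. For a row or row node $x$, Cauchy–Schwarz gives
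$$\tilde A_x\tilde A_x'\preceq d_x\sum_b\frac{m_{xb}}{d_b}\,e_be_b'\otimes I.$$
So Lemma B.1 applies with rows and columns exchanged. It shows that $B'B$ is within $\lesssim\rho^2$ of $G'G\otimes I$. By Weyl's inequality, the squared singular values of $Y$ are within $\lesssim\rho^2$ of those of $G\otimes I$.

Item 3 of the lemma is the case where each Gaussian factor is multiplied by $\nu^{-1/2}$ times the indicator of layer $0$. For item 2, use the scalars $\nu^{-1/2}$ times the indicator of layer $l$. By item 1, $Y$ is then the normalized biadjacency matrix of $\mathcal G_l$, up to row and column scalings by $1\pm\eta$. ∎

## Appendix C. Time Complexity

There are at most $n$ convex steps and $n^2$ linear steps. Generic ranks, and hence the ties, are found whp by substituting random integers for the factors. It remains to bound the growth of rounding errors.

*Linear steps.* Each solves a consistent system of known rank. Its matrix is a product of two factors. The first has entries that are zero or signed coordinates of the $u_i$. The second is block diagonal with blocks $\Sigma V_{J_B^0}'$. The version with rows and columns exchanged is the same.

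A minor of the first factor or of $V_{J_B^0}$ that does not vanish identically is an integer polynomial $p$, of degree $k\le n^2$, in standard Gaussians. Its top Hermite coefficients show that $\mathbb Ep^2\ge1$. The Carbery–Wright inequality [26] states that
$$\Pr\big(|p|\le t\,(\mathbb Ep^2)^{1/2}\big)\le Ck\,t^{1/k}.$$
So whp all nonzero singular values of these systems lie between $(2^{n^C}\kappa)^{-1}$ and $n^C\kappa$.

Solving by a pseudo-inverse truncated to the known rank therefore amplifies a small error by at most $2^{n^C}\kappa^C$. The same holds for the computation of the projectors $\Pi_1,\Pi_2$ with $\mathcal X=\{X:X=\Pi_1X\Pi_2\}$.

*Convex steps.* Minimize
$$f(X)+\Lambda^2\big(\|P_E(X-L)\|_F+\|X-\Pi_1X\Pi_2\|_F\big)$$
over a ball of radius $n^C\kappa$, which whp contains $L$. Apply Proposition 5.1 to $\Pi_1X\Pi_2$. It shows that this objective exceeds its value at $L$ by at least $\|X-L\|_F/\Lambda$.

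An error $\delta$ in the data changes the objective on the ball by at most $n^C\Lambda^2\kappa\delta$. The ellipsoid method [27] minimizes it to accuracy $\delta$ in time $\mathrm{poly}(n,\log(\kappa\Lambda/\delta))$. So this step also amplifies errors by at most $2^{n^C}\kappa^C$.

Thus $\mathrm{poly}(n,\log\kappa)+\log(1/\varepsilon)$ bits suffice throughout. This proves item 3 of Theorem 2.2. ∎

## Appendix D. Preliminaries

**Lemma D.1 (Cauchy–Schwarz, as in [1]).** For vectors $x_e,y_e$, the matrix $A=\sum_ex_ey_e'$ satisfies $AA'\preceq\|\sum_ey_ey_e'\|\sum_ex_ex_e'$.

*Proof.* Write $A=XY'$ and use $Y'Y\preceq\|YY'\|\,I$. ∎

**Theorem D.2 (Matrix Bernstein [28]).** Let $X_j$ be independent, mean-zero $k_1\times k_2$ matrices with $\|X_j\|\le b$. Let $\sigma^2=\max\{\|\sum\mathbb EX_jX_j'\|,\|\sum\mathbb EX_j'X_j\|\}$. Then
$$\Pr\Big(\Big\|\sum_jX_j\Big\|\ge t\Big)\le(k_1+k_2)\exp\Big(\frac{-t^2}{2\sigma^2+2bt/3}\Big).$$

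**Lemma D.3.** Let $\xi_j$ be at most $n$ independent vectors of one of these types: standard Gaussian; the scalar $\nu^{-1/2}\mathrm{Bernoulli}(\nu)$; or an independent product of the two. Let $A_j,B_j$ be fixed matrices of dimensions at most $n^C$. Then whp
$$\Big\|\sum_jA_j(\xi_j\xi_j'-I)B_j'\Big\|\lesssim\Big\|\sum_j\|B_j\|_F^2A_jA_j'\Big\|^{1/2}+\Big\|\sum_j\|A_j\|_F^2B_jB_j'\Big\|^{1/2}+\max_j\|A_j\|_F\|B_j\|_F .$$
In particular, $\|\sum_jA_j\xi_j\xi_j'A_j'\|\lesssim\|\sum_jA_jA_j'\|+\max_j\|A_j\|_F^2$.

*Proof.* In each case $\mathbb E\xi_j\xi_j'=I$. For some $\lambda\lesssim1$, whp $\|A_j\xi_j\|\le\lambda\|A_j\|_F$ and $\|B_j\xi_j\|\le\lambda\|B_j\|_F$.

Truncate $A_j\xi_j\xi_j'B_j'$ to this event. By Cauchy–Schwarz, its mean changes by $\lesssim\|A_j\|_F\|B_j\|_F/n$. The truncated matrix has norm at most $\lambda^2\|A_j\|_F\|B_j\|_F$. Its two second moments are at most $\lambda^2\|B_j\|_F^2A_jA_j'$ and $\lambda^2\|A_j\|_F^2B_jB_j'$. Apply Theorem D.2 after centering.

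The last statement follows by taking $B_j=A_j$ and using $2\sqrt{xy}\le x+y$. ∎
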